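\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\E}{\mathbf E}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\CC}{\mathbf C}
\newcommand{\dd}{\mathrm d}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Res}{Res}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{On the rank resilience of random symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many entries of a random symmetric matrix must be changed to make it singular. For the adjacency matrix of $G(n,p)$, with $p$ fixed, one must add or delete $(\min\{p,2p(1-p)\}+o(1))n$ edges. For symmetric sign matrices the answer is $(1/2+o(1))n$, which is the symmetric form of Vu's rank resilience conjecture.
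\end{abstract}
\maketitle

\section{Introduction and Statement of Main Results}

Fix $0<p<1$, and let $Q=Q(n,p)$ be the adjacency matrix of $G(n,p)$. Thus $Q$ is symmetric with zero diagonal, and its entries above the diagonal are independent, equal to $1$ with probability $p$ and to $0$ otherwise. An event holds \emph{almost surely} if its probability tends to $1$ as $n\to\infty$.

Costello, Tao and Vu \cite{CTV} proved that $Q$ is almost surely nonsingular. For symmetric sign matrices, Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} showed that the singularity probability is exponentially small, and the sharp rate $(1/2+o(1))^n$ was obtained in \cite{OAI}. Liang, Yu and Yu \cite{LYY} proved an exponential bound for arbitrary independent entries whose atoms are bounded away from $1$. Here we ask how robust nonsingularity is, in the sense of resilience \cite{SV}.

\begin{definition}
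The \textbf{rank resilience} $\Res(Q)$ is the least number of edges which must be added or deleted to make $Q$ singular.
\end{definition}

{\it Examples.} Isolating a vertex creates a zero row and takes $(p+o(1))n$ changes. Giving two vertices the same neighborhood creates two equal rows and takes $(2p(1-p)+o(1))n$ changes. So almost surely $\Res(Q)\le(\kappa+o(1))n$, where
$$\kappa=\kappa(p):=\min\{p,\,2p(1-p)\}.$$

Vu \cite{Vu1}, \cite[Conjecture 11.5]{Vu2} conjectured that for a square matrix of independent signs nothing is asymptotically cheaper than making two rows equal. Ferber, Luh and McKinley \cite{FLM} proved a rectangular version: an $n\times m$ sign matrix with $m\ge n+n^{1-\ep/6}$ almost surely keeps full rank under any $(1-\ep)m/2$ changes.

For symmetric matrices the best lower bound we know of is $\Omega(n/\ln n)$, which follows from \cite{LYY} by a union bound. No estimate for the singularity probability can give more in this way. There are about $n^{cn}$ ways to make $cn$ changes, whereas a zero row alone has probability $e^{-O(n)}$.

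Our main result is that the two examples above are asymptotically optimal.

\begin{theorem}\label{thm:graph}
Fix $0<p<1$ and $0<\ep<\kappa$. With probability $1-o(1/n)$, every symmetric $0/1$ matrix which differs from $Q(n,p)$ in at most $(\kappa-\ep)n$ positions above the diagonal, and arbitrarily on the diagonal, is nonsingular. In particular, almost surely
$$\Res(Q(n,p))=(\min\{p,\,2p(1-p)\}+o(1))n .$$
\end{theorem}

The case $p=1/2$ gives the symmetric form of Vu's conjecture. Let $S_n$ be a symmetric matrix with independent uniform signs on and above the diagonal. A \emph{switch} changes the sign of an entry and of its mirror image.

\begin{theorem}\label{thm:sign}
Almost surely, the least number of switches which make $S_n$ singular is $(1/2+o(1))n$. This remains true if switches on the diagonal are not counted.
\end{theorem}

In particular we obtain the symmetric form of a second conjecture of Vu \cite[Conjecture 11.6]{Vu2}.

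\begin{corollary}
Almost surely, all $2^n$ matrices obtained from $S_n$ by switching diagonal entries are nonsingular.
\end{corollary}

We do not treat the non-symmetric model in this paper.

\section{The Idea of the Proofs and Some Lemmas}

Throughout, logarithms are natural, constants may depend on $p$ and $\ep$, and
$$\ell:=\ln n,\qquad \Delta:=\tfrac12n\ln n,\qquad K:=\lfloor n/\ell^{10}\rfloor .$$
A vector is \emph{short} if its norm is $n^{O(1)}$. Let $\mu$ be the law of the symmetric $n\times n$ matrix with independent Bernoulli($p$) entries on and above the diagonal.

We first set aside the dependencies which involve few rows. Fix a sequence $\eta_n\to0$.

\begin{definition}
A symmetric $n\times n$ $0/1$ matrix $A$ is \textbf{regular} if the following hold for every principal submatrix $B$ of order at least $n-n/\ell$ and every prime $q$.

R1. Every nonzero kernel vector of $B$ modulo $q$ has at least $n/\ell^2$ nonzero entries. Every real unit vector $y$ with $|By|\le n^{-10}$ has at least $n/\ell^2$ entries of modulus at least $n^{-10}$.

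R2. $B$ has corank at most $n^{2/3}$ modulo $q$, and at most $n^{2/3}$ singular values in $[0,n^{-10}]$.

R3. $A$ has at most $\eta_nn$ singular values below $\sqrt n/\ell$.
\end{definition}

\begin{lemma}\label{lem:regular}
For a suitable $\eta_n\to0$, with probability $1-o(1/n)$ all the matrices considered in Theorem \ref{thm:graph} are regular.
\end{lemma}

Theorem \ref{thm:graph} will follow from the next estimate. When $p=1/2$ we need the full exponent $1/2$.

\begin{theorem}\label{thm:main}
Let $\mathcal A$ be the set of regular matrices of corank one. Then $\mu(\mathcal A)\le n^{-(1/2-o(1))n}$.
\end{theorem}

The proof is a compression argument. Seen from a set $V$ of indices, the rest of a matrix is summarized by a lattice. We show that enlarging $V$ by one index reveals about $\Delta$ units of information, even for a random member of $\mathcal A$. On the other hand, naming a second member of $\mathcal A$, which differs from the first only on a block, gives away only $-\ln\mu(\mathcal A)$ units. We show that its singularity shortens the description of the lattice by about $\Delta$.

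\begin{definition}
Let $M$ be a symmetric integer matrix of order $O(n)$ with bounded entries, let $V$ be a set of $O(K)$ indices, and let $R$ consist of the rows of $M$ outside $V$. The pair $(M,V)$ is \textbf{admissible} if $R$ is surjective over $\Z$, its singular values are at least $n^{-21}$, and $\frac12\ln\det(RR^T)=\Delta+o(\Delta)$. Put
$$\Lambda(M,V):=\{(y_V,(My)_V):\ y\text{ integral},\ Ry=0\}.$$
The \textbf{window} $\Gamma(M,V)$ is the pair $(\Lambda(M,V),M_{VV})$.
\end{definition}

\begin{lemma}\label{lem:pin}
Let $B$ be a principal submatrix of a regular matrix, of order at least $n-n/\ell$. Let $V$ be a uniformly random set of a given size between $n^{0.9}$ and $10K$. Then $(B,V)$ is admissible with probability at least $1-e^{-n^{0.8}}$.
\end{lemma}

For an admissible pair, $y$ is determined by its image in $\Lambda(M,V)$, since $R^T$ is injective. So an integer vector $x$ defines a linear form $y\mapsto x\cdot y$ on $\Lambda(M,V)$. We call it the \textbf{signature} $Z(x)$ of $x$ on $V$. It is additive in $x$.

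For nonsingular $M$, let $d_1(M),d_2(M),\dots$ be the invariant factors of its cokernel, ordered so that $d_{i+1}\mid d_i$. Let $g_i(M)$ be the maximum of $1$ and the $i$th largest singular value of $M^{-1}$. Set
$$\alpha_i(M):=\ln (d_ig_i),\qquad \rho(M):=\sum_{q\text{ prime},\ q\mid d_1,\ q\nmid d_2}\ln q .$$
For singular $M$ put $\rho(M):=0$.

\begin{lemma}\label{lem:window}
Let $(M,V)$ be admissible, $x$ a short integer vector, and $J$ a set of $j$ indices outside $V$. All lists below can be computed from the given data.

(a) $\Lambda(M,V)$ is a primitive lattice of rank $|V|$ and covolume $e^{\Delta+o(\Delta)}$.

(b) Given $\Lambda(M,V)$, the signature $Z(x)$ lies in a list of size $e^{\Delta+o(\Delta)}$.

(c) $\Lambda(M,V\cup J)$ determines $\Lambda(M,V)$ and the signatures $Z(e_i)$, $i\in J$. Given these, it lies in a list of size $n^{O(j^2)}$. Given $\Lambda(M,V\cup J)$ and $Z(x)$, the signature of $x$ on $V\cup J$ lies in a list of size $n^{O(j)}$.

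(d) Let $M$ be nonsingular. Then $\Lambda(M,V)$ and $G:=(M^{-1})_{VV}$ determine each other, and given these, so do $Z(x)$ and $(M^{-1}x)_V$. If $K\le|V|\le K+O(1)$, then $\sum_{i\le K}\alpha_i(M)=\Delta+o(\Delta)$.
\end{lemma}

We write $\HH$ and $\II$ for Shannon entropy and mutual information. The next lemma says that the list in (b) cannot be much shortened. We prove it by exposing the matrix minor by minor and showing that a deficiency drifts to zero. This scheme is used for the rank in \cite{CTV,CV}; here the deficiency is one of entropy.

\begin{lemma}\label{lem:entropy}
Let $A$ be a random regular matrix whose law is invariant under relabeling the indices and has relative entropy at most $\Delta$ with respect to $\mu$. If $K\le|V|\le2K$ and $i\notin V$, then $\HH(Z(e_i)\mid\Gamma(A,V))=\Delta+o(\Delta)$.
\end{lemma}

\begin{lemma}\label{lem:thin}
Suppose that $\mu(\mathcal A)\ge e^{-(1-\ep)\Delta}$. Let $A$ have law $\mu(\cdot\mid\mathcal A)$, let $v$ span its kernel, and fix a set $W$ of size $K$. Almost surely $v$ has the following property: if the $\xi_i$ are independent Bernoulli($p$) variables, then every atom of $\sum_{i\in W}\xi_iv_i$ has mass at most $5e^{-\ell^{12}}$.
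\end{lemma}

Let $\CC(u\mid v)$ denote conditional Kolmogorov complexity, multiplied by $\ln2$. All our objects are strings of length $n^{O(1)}$. We use three standard facts \cite{LV}. Only $O(e^m)$ strings $u$ have $\CC(u\mid v)\le m$. A member $u$ of a list of size $e^m$ computable from $v$ has $\CC(u\mid v)\le m+O(\ell)$. Finally,
\begin{equation}\label{eq:sym}
\CC(u,u'\mid v)=\CC(u\mid v)+\CC(u'\mid u,v)+O(\ell).
\end{equation}

\begin{definition}
Let $(M,V)$ be admissible, with $M$ nonsingular and $K\le|V|\le K+O(1)$, and let $x$ be a short integer vector. The \textbf{defect} of $(M,V,x)$ is
$$\Delta-\CC\big((M^{-1}x)_V\mid (M^{-1})_{VV}\big).$$
\end{definition}

By Lemma \ref{lem:window}, defects are at least $-o(\Delta)$. Our last lemma concerns an augmentation
$$B^+=\begin{pmatrix}B&z\\ z^T&c\end{pmatrix},$$
whose last index we call $t$. If $B$ is nonsingular, a \textbf{backward defect} $f^-$ is the defect of some triple $(B,V,z)$. If $B^+$ is nonsingular, a \textbf{forward defect} $f^+$ is the defect of some triple $(U^TB^+U,V^+,U^Te_t)$, where $U$ is unimodular and $\|U^{\pm1}\|=O(1)$.

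\begin{lemma}\label{lem:defect}
The following inequalities hold up to errors $o(\Delta)$.

(a) If $B$ is nonsingular and $B^+$ is singular, then $f^-\ge\alpha_1(B)/2$.

(b) If both are nonsingular, then $f^-+f^+$ is at least each of
$$\sum_{i=2}^K\alpha_i(B),\qquad\sum_{i=2}^K\alpha_i(B^+),\qquad\ln\min\{g_1(B),g_1(B^+)\}.$$

(c) If $B^+$ is nonsingular, then $f^+\ge\rho(B^+)-\rho(B)$.

(d) If $B^+$ is nonsingular and $\ln d_1(B^+)\ge(1-\theta)\Delta$, then $\rho(B)\ge(1-7\theta)\Delta-2f^+$.
\end{lemma}

We record two elementary facts. First, if the inverses of $M$ and $M'$, padded with zeros, differ by a matrix of rank at most $r$, then
\begin{equation}\label{eq:interlace}
d_{i+r}(M)\mid d_i(M'),\qquad g_{i+r}(M)\le g_i(M').
\end{equation}
The second statement is Weyl's inequality. For the first, the integer vectors killed by the difference have isomorphic images in the two cokernels, and the quotients are generated by $r$ elements.

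Second, if a law has relative entropy at most $D$ with respect to a reference law, then an event of reference probability at most $e^{-L}$ has probability at most
\begin{equation}\label{eq:KL}
(D+1)/L .
\end{equation}

We now prove Theorem \ref{thm:main} from these lemmas, whose proofs occupy the sections after it.

\section{Proof of Theorem \ref{thm:main}}

Suppose that $h:=-\ln\mu(\mathcal A)\le(1-\ep)\Delta$ for some fixed $\ep>0$ and infinitely many $n$. Let $k$ be a large constant. Fix disjoint sets $W$ of size $K$ and $I=\{i_1,\dots,i_k\}$, and put $W'=W\cup I$.

Sample $A$ from $\mu(\cdot\mid\mathcal A)$. Obtain $A'$ by resampling the block $A_{W'W'}$ from its conditional law given all other entries. Then $A'$ has the same law as $A$, and $E:=A-A'$ is supported on $W'\times W'$. Let $v$ span the kernel of $A$, and write $\Gamma=\Gamma(A',W)$ and $\Gamma'=\Gamma(A',W')$.

\subsection*{Step 1: a typical pair}
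Almost surely the following hold.

P1. $(A',V)$ is admissible for $W\subset V\subset W'$, and $\CC(\Gamma'\mid\Gamma)\ge k\Delta-o(\Delta)$.

P2. For all but $o(K)$ indices $a\in W$, the pair $(A,W'\setminus a)$ is admissible and the signature of $e_a$ has complexity at least $\Delta-o(\Delta)$ given $\Gamma(A,W'\setminus a)$.

P3. $\CC(A_{W'W'}\mid A')\ge\CC(A_{W'W'})-h-o(\Delta)$.

P4. $(Ev)_{i_1}\ne0$. For each $j\le k$, there are $\Omega(K)$ indices $a\in W$ with $E_{ai_j}\ne0$ and $E_{ai_l}=0$ for all $l<j$.

\smallskip
Admissibility follows from Lemma \ref{lem:pin}. By Lemmas \ref{lem:window} and \ref{lem:entropy}, given $\Gamma$ the window $\Gamma'$ lies in a list of size $e^{k\Delta+o(\Delta)}$ and has entropy $k\Delta-o(\Delta)$. For fixed $\gamma>0$ it therefore almost surely avoids any set of size $O(e^{(k-\gamma)\Delta})$ determined by $\Gamma$. This proves P1. The same argument and Markov's inequality prove P2.

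Given the entries outside the block, the set of blocks which complete them to a member of $\mathcal A$ has $\mu$-measure at least $e^{-h-n}$, except with probability $e^{-n}$. Hence almost surely $\CC(A_{W'W'}\mid A')\ge-\ln\mu(A_{W'W'})-h-2n$. Also $\CC(A_{W'W'})\le-\ln\mu(A_{W'W'})+O(\ell)$, as one sees by first specifying the number of ones. This proves P3.

Given $A$, the block $A'_{W'W'}$ has expected relative entropy at most $h$ with respect to product measure. Choose $\lfloor|W'|/k\rfloor$ disjoint $k$-sets of its rows. Each independent entry belongs to at most two of them. By Shearer's inequality and symmetry, $A'_{IW'}$ has expected relative entropy $O(h/K)=O(\ell^{11})$. Under product measure, P4 fails with probability $O(e^{-\ell^{12}})$ for typical $A$, by Lemma \ref{lem:thin} and Chernoff's bound. So P4 follows from \eqref{eq:KL}.

Fix a pair $A,A'$ satisfying P1--P4. The rest of the proof is deterministic. Expand $\CC(\Gamma',A_{W'W'}\mid\Gamma)$ in both orders using \eqref{eq:sym}. Since $\Gamma$, $A_{W'W'}$ and $O(K)$ further bits determine $E$, P1 and P3 give
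\begin{equation}\label{eq:lower}
\CC(\Gamma'\mid\Gamma,E)\ge k\Delta-h-o(\Delta).
\end{equation}

\subsection*{Step 2: a chain of augmentations}
Let $P$ be a diagonal integer matrix supported on $W'$, with $O(1)$ nonzero entries, all bounded. For $0\le j\le k$, let $M_j(P)$ be the matrix of the quadratic form
$$y^TA'y+\tilde y^T(E+P)\tilde y,\qquad \tilde y:=y+\sum_{l\le j}t_le_{i_l},$$
in the variables $(y,t_1,\dots,t_j)$. Then $M_0(P)=A+P$, and $M_j(P)$ is an augmentation of $M_{j-1}(P)$. The new column $z_j$ has $y$-part $(E+P)e_{i_j}$.

\smallskip
\textbf{Claim 1:} If $M_{j-1}(P)$ is nonsingular, the $j$th augmentation has a backward defect which is $o(\Delta)$.

\begin{proof}
Choose $a\in W$ as in both P2 and P4, with $P_{aa}=0$. Let $V$ consist of $W'\setminus a$ and the indices of $t_1,\dots,t_{j-1}$. The rows of $M_{j-1}(P)$ outside $V$ are those of $A$ outside $W'\setminus a$, padded with zeros. So $(M_{j-1}(P),V)$ is admissible. Its lattice can be computed from $\Gamma(A,W'\setminus a)$, $P$ and the rows of $E$ in $I$, and the last two cost $O(K)$ bits. Outside $V$ we have $z_j=\pm e_a$, so the signature of $z_j$ determines that of $e_a$. Now apply P2.
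\end{proof}

\textbf{Claim 2:} If $M_1(P),\dots,M_k(P)$ are nonsingular, the $k$ augmentations have forward defects $f_1,\dots,f_k$ with $\sum_jf_j\le h+o(\Delta)$.

\begin{proof}
In $M_j(P)$, replace each variable $t_l$ by $y_l^*:=y_{i_l}+t_l$. Let $W_j=W\cup\{i_{j+1},\dots,i_k\}$, and let $V_j$ consist of $W_j$ and the starred indices. The term $\tilde y^T(E+P)\tilde y$ now involves only variables in $V_j$. So the rows outside $V_j$ are those of $A'$ outside $W_j$, padded with zeros, and the pair is admissible. Given $E$ and $P$, its lattice and $\Lambda(A',W_j)$ determine each other.

Let $f_j$ be the defect for $V_j$ and the vector representing the linear form $t_j=y_j^*-y_{i_j}$. Its signature determines the signature of $e_{i_j}$ for $(A',W_j)$. By Lemma \ref{lem:window}(c), we can pass from $\Lambda(A',W_j)$ to $\Lambda(A',W_{j-1})$ at cost $\Delta-f_j+O(\ell)$. Hence $\CC(\Gamma'\mid\Gamma,E)\le k\Delta-\sum_jf_j+o(\Delta)$. Compare with \eqref{eq:lower}.
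\end{proof}

\subsection*{Step 3: the unperturbed chain is nonsingular}
Write $M_j=M_j(0)$. Its corank is at most $k+1$. If a kernel vector has $\tilde y=0$ on $W'$, then $A'y=0$ and $y_W=0$, so it vanishes by admissibility. Thus some set of at most $k+1$ coordinates of $\tilde y$ in $W'$ restricts to a basis of the dual of the kernel. The product of the corresponding entries of $P$ has a nonzero coefficient in the multi-affine polynomial $\det M_j(P)$. We can therefore choose $P$ with at most $(k+1)^2$ nonzero entries, all in $\{1,\dots,k+1\}$, so that $M_0(P),\dots,M_k(P)$ are all nonsingular.

By the two claims and Lemma \ref{lem:defect}(b), some $j$ has $\sum_{i=2}^K\alpha_i(M_j(P))\le\Delta/2$. If $M_l$ is nonsingular, its inverse differs from that of $M_j(P)$ in rank at most $r:=k+(k+1)^2$. By \eqref{eq:interlace}, $\sum_{i=r+2}^K\alpha_i(M_l)\le\Delta/2$. Lemma \ref{lem:window}(d) then gives $\alpha_1(M_l)\ge\Delta/(3r+3)$.

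For $l<k$, Claim 1 and Lemma \ref{lem:defect}(a) now show that $M_{l+1}$ is nonsingular whenever $M_l$ is. Finally $M_1$ is nonsingular, since $A$ has corank one and $v\cdot z_1=(Ev)_{i_1}\ne0$. So $M_1,\dots,M_k$ are nonsingular.

\subsection*{Step 4: conclusion}
Apply Claim 2 with $P=0$. Since each $f_j\ge-o(\Delta)$, there is $2\le j<k$ with $f_j,f_{j+1}\le3\Delta/k$. Apply Lemma \ref{lem:defect}(b) and Claim 1 to $M_j$ and $M_{j+1}$. Up to $o(\Delta)$, both matrices have $\sum_{i=2}^K\alpha_i\le3\Delta/k$, and one of them, say $M_l$, has $\ln g_1\le3\Delta/k$. Therefore $\ln d_1(M_l)\ge(1-7/k)\Delta$, and Lemma \ref{lem:defect}(d) gives
$$\rho(M_{l-1})\ge(1-55/k)\Delta-o(\Delta).$$
The matrix $M_0=A$ is singular, so $\rho(M_0)=0$. Summing Lemma \ref{lem:defect}(c) over the first $l-1$ augmentations, we obtain
$$h\ge\sum_{i<l}f_i-o(\Delta)\ge(1-55/k)\Delta-o(\Delta).$$
For $k>55/\ep$ this is a contradiction. \qed

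\section{Proofs of Lemmas \ref{lem:regular} and \ref{lem:pin}}

\subsection*{Proof of Lemma \ref{lem:regular}}
We start with R1. Fix a set $S$ of $s\le n/\ell^2$ indices, and let $Q'$ be the block of $Q$ with columns in $S$ and rows outside $S$. Its entries are independent.

A fixed nonzero $y\in\F_q^S$ is orthogonal to a given row with probability at most $1-\kappa$. Indeed, if $y$ has one nonzero entry, the probability is $1-p$. Otherwise condition on all but two entries of the row, both in the support of $y$. No two solutions differ in exactly one place, so the probability is at most $p^2+(1-p)^2$. By Chernoff's bound, with probability $1-e^{-\Omega(n)}$ at least $(\kappa-\ep/2)n$ rows of $Q'$ are not orthogonal to $y$.

If this fails for some $y$, choose fewer than $s$ rows spanning all those orthogonal to $y$. Replace $y$ by a canonical nonzero vector orthogonal to the chosen rows; this vector is independent of the other rows. Moreover, a failure modulo a prime $q>s!$ implies a failure over $\Q$, and hence modulo $2$. So a union bound over $e^{O(n/\ell)}$ choices covers all $S$, $q$ and $y$. Each changed edge affects at most one row of $Q'$, and passing to $B$ deletes at most $n/\ell$ rows. Thus $By\ne0$.

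The real case is similar. If R1 fails, then $|By|\le n^{-7}$ for some $S$ and some $y$ in a fixed $n^{-9}$-net of the unit vectors supported on $S$. There are $e^{O(n/\ell)}$ such $y$. For each of them, a row of $Q'$ has product at most $n^{-7}$ in modulus with probability at most $1-\kappa$. The same two cases apply, according as $y$ has one or several entries of modulus above $n^{-3}$.

For R2, suppose that $|By|\le n^{-10}|y|$ on a space of dimension $r=\lceil n^{2/3}\rceil$. By choosing a largest $r\times r$ minor of a basis, we find an $r$-set $T$ and a basis $(u_i)_{i\in T}$ which restricts to the standard basis on $T$ and has entries of modulus at most $1$. Suppose $\tilde B$ also has such a basis $(\tilde u_i)$ and agrees with $B$ outside $T\times T$. Then for $i,j\in T$,
$$(B-\tilde B)_{ij}=u_i^T(B-\tilde B)\tilde u_j=O(n^{-8}),$$
so $B=\tilde B$. The same identity applies modulo $q$. Fix $T$, $q$, the index set of $B$, the diagonal and the set of changed pairs. The block on $T$ is then determined by the other entries, so the probability is $e^{-\Omega(n^{4/3})}$. As before we may assume $q\le n!$, so there are only $e^{O(n\ell)}$ choices.

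For R3, the semicircle law shows that the expected number of singular values of $Q$ below $2\sqrt n/\ell$ is $o(n)$. Changing one row and column changes this number by $O(1)$. By Azuma's inequality it is $o(n)$ with probability $1-o(1/n)$. Our perturbations have squared Frobenius norm $O(n)$, and so have $O(\ell^2)$ singular values above $\sqrt n/\ell$. Now use Weyl's inequality. \qed

\subsection*{Proof of Lemma \ref{lem:pin}}
Expose $V$ in two halves $V_1,V_2$. Let $U$ be spanned by the singular vectors of $B$ with singular value at most $n^{-10}$. By R2, its unit sphere has an $n^{-11}$-net of size $n^{O(n^{2/3})}$. By R1, $V_1$ contains an index of a large entry of every net vector, except with probability $\exp(-\Omega(n^{0.9}/\ell^2))$. Then every unit vector $y$ vanishing on $V_1$ is at distance at least $n^{-10}/4$ from $U$, so $|By|\ge n^{-21}$. This bounds the singular values of $R$.

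The columns outside $V_1$ are now independent. Fix a nonzero maximal minor of them. It has at most $n^2$ prime factors $q$. For each such $q$, the kernel of $B$ modulo $q$ has at most $n^{n^{2/3}}$ minimal supports, all of size at least $n/\ell^2$. With a failure probability of the same form, $V_2$ meets all those which $V_1$ misses. The rows of $R$ are then independent modulo every prime, so $R$ is surjective over $\Z$.

Finally, by R3 and interlacing, all but $o(n)$ singular values of $R$ are at least $\sqrt n/\ell$. The others are at least $n^{-21}$. With Hadamard's inequality this gives $\frac12\ln\det(RR^T)=\Delta+o(\Delta)$. \qed

\section{Proof of Lemma \ref{lem:thin}}

We use Hal\'asz's Fourier method \cite{Hal}, with Bohr sets as containers in the manner of \cite{CMMM}. Let $L=\ell^{12}$ and choose a prime $q\in[e^L,2e^L]$. Scale $v$ to be a primitive integer vector, and reduce it modulo $q$. Fix $S\subset W$ of size $\lfloor n/L^2\rfloor$, and put
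$$T:=\Big\{\theta\in\F_q:\ \sum_{i\in S}\|\theta v_i/q\|^2\le L^2\Big\},$$
where $\|\cdot\|$ is the distance to $\Z$. By Fourier inversion, every atom of $\sum_{i\in S}\xi_iv_i$ modulo $q$ has mass at most
\begin{equation}\label{eq:atom}
\frac1q\sum_\theta\exp\Big(-c\sum_{i\in S}\|\theta v_i/q\|^2\Big)\le\frac{|T|+1}q .
\end{equation}
It suffices to show that almost surely $|T|\le4$.

By symmetry $S$ may be regarded as a random set. So by Chernoff's bound and a union bound over $\theta$, almost surely
\begin{equation}\label{eq:rep}
\sum_{i\le n}\|\theta v_i/q\|^2\le5L^4\quad\text{for all }\theta\in T .
\end{equation}
We count the vectors $v\in\F_q^n$ with at least $n/\ell^2$ nonzero entries which satisfy \eqref{eq:rep} and $|T|\ge5$. There are $e^{o(n)}$ choices for $v_S$, and $v_S$ determines $T$. Let $\psi(x)$ be the average of $\|\theta x/q\|^2$ over $\theta\in T$. All but $5n/L^4$ entries of $v$ lie in $\mathcal B:=\{x:\psi(x)\le L^8/n\}$. In particular $\mathcal B$ contains a nonzero element, as well as $0$.

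Let $m=\lfloor\sqrt n/(10L^4)\rfloor$. The $m$-fold sumset of $\mathcal B$ lies in $\{\psi\le1/100\}$. On the latter set the Fourier transform of $1_T$ has modulus at least $|T|/2$, so by Parseval's identity the set has size at most $4q/|T|<q$. The Cauchy--Davenport inequality gives $|\mathcal B|\le8q/(m|T|)$.

Thus each $v_S$ has at most $e^{O(n)}(q/(m|T|))^{n-|S|}$ extensions. By \eqref{eq:atom}, applied to the rows outside $S$, each of them is a kernel vector modulo $q$ with $\mu$-probability at most $(2|T|/q)^{n-|S|}$. The total is
$$e^{O(n)}m^{-(n-|S|)}=e^{-\Delta+o(\Delta)}=o(\mu(\mathcal A)),$$
which proves the lemma. \qed

\section{Proofs of Lemmas \ref{lem:window} and \ref{lem:defect}}

\subsection*{Proof of Lemma \ref{lem:window}}
The matrix $R^T$ has an integer left inverse, and a real left inverse of norm $n^{O(1)}$. Hence
\begin{equation}\label{eq:control}
y\text{ is integral if }y_V\text{ and }My\text{ are},\qquad |y|\le n^{O(1)}(|y_V|+|My|).
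\end{equation}
The integer kernel of $R$ has covolume $\det(RR^T)^{1/2}$, so (a) follows.

The kernel of $M$ restricts injectively to $V$. So adding a suitable $0/1$ diagonal matrix on $V$ makes $M$ nonsingular. This matrix can be chosen from $\Lambda(M,V)$ alone, and it changes the lattice by a known shear. We may therefore assume that $M$ is nonsingular.

Let $\Lambda_0=\{b\in\Z^V:Gb\in\Z^V\}$ and $w=(M^{-1}x)_V$. By \eqref{eq:control}, $\Lambda(M,V)=\{(Gb,b):b\in\Lambda_0\}$, the signature of $x$ is $b\mapsto w\cdot b$, and the cokernel of $M$ is $\mathcal G:=\Z^V/\Lambda_0$.

Choose $y$ such that $My$ agrees with $x$ outside $V$, and put $b=x-My$, which is supported on $V$. Then
\begin{equation}\label{eq:decomp}
M^{-1}x=y+M^{-1}b,\qquad w=y_V+Gb .
\end{equation}
We can take $y,b$ integral. Alternatively, we can take them real and short, depending linearly on $x$.

Let $\psi_i$ be orthonormal eigenvectors of $G$, with eigenvalues $\gamma_i$ in decreasing order of modulus. By \eqref{eq:control}, \eqref{eq:decomp} and the min-max principle,
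$$\max(1,|\gamma_i|)\le g_i\le n^{O(1)}\max(1,|\gamma_i|).$$
The covolume of $\Lambda(M,V)$ is $|\mathcal G|\det(I+G^2)^{1/2}$, so $\sum_{i\le|V|}\alpha_i=\Delta+o(\Delta)$. Since the $\alpha_i$ decrease, (d) follows.

Choose a basis $\phi_i$ of $\Z^V$ such that the vectors $d_i\phi_i$ form a basis of $\Lambda_0$. By \eqref{eq:control},
\begin{equation}\label{eq:basis}
d_iM^{-1}\phi_i\text{ is integral},\qquad|M^{-1}\psi_i|\le n^{O(1)}g_i .
\end{equation}
The integral form of \eqref{eq:decomp} shows that $w\equiv G\beta\pmod{\Z^V}$ for a unique $\beta\in\mathcal G$. We can describe $w$ by giving:

(i) the class $\beta$, or equivalently the residues of the integers $d_i\phi_i\cdot w$ modulo $d_i$;

(ii) the integer parts of the numbers $\psi_i\cdot w$, which have modulus at most $n^{O(1)}g_i$;

(iii) $O(K\ell)$ more bits, since $w$ is now known modulo $\Z^V$ and to within distance $|V|^{1/2}$.

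\noindent This proves (b).

The first statement in (c) is immediate from the definition. For the other two, it suffices to show that if $x'$ is another short integer vector, then $G,w,w'$ leave $n^{O(1)}$ possibilities for $x^TM^{-1}x'$. By \eqref{eq:decomp} this number equals $x\cdot y'+w\cdot b'$.

Take any integral $\tilde b$ with $w'-G\tilde b$ integral. The integral form of \eqref{eq:decomp} gives $b'-\tilde b\in\Lambda_0$, so $x^TM^{-1}x'\equiv w\cdot\tilde b\pmod 1$. Next take any short real $\tilde b$ with $w'-G\tilde b$ short. In the real form of \eqref{eq:decomp}, $G(b'-\tilde b)$ is short, so
$$w\cdot(b'-\tilde b)=y_V\cdot(b'-\tilde b)+b\cdot G(b'-\tilde b)$$
has modulus $n^{O(1)}$. Thus $x^TM^{-1}x'$ is known modulo $1$ and to within $n^{O(1)}$. \qed

\subsection*{Proof of Lemma \ref{lem:defect}}
We keep this notation. The description (i)--(iii) has length $\Delta+o(\Delta)$, so any saving in (i) or (ii) bounds the defect from below, up to $o(\Delta)$.

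An integer of size $n^{O(n)}$ has $O(n)$ distinct prime factors. Specifying their exponents, or specifying a divisor, costs $O(n\ln\ell)=o(\Delta)$. Specifying a divisor of every $d_i$ also costs $o(\Delta)$, since $d$ has $O_\gamma(d^\gamma)$ divisors for each $\gamma>0$.

The pairing $\langle\beta,\beta'\rangle=\beta^TG\beta'\in\Q/\Z$ on $\mathcal G$ is nondegenerate. Write $\mathcal Q(\beta)=\langle\beta,\beta\rangle$. The two forms of \eqref{eq:decomp} give
\begin{equation}\label{eq:quad}
x^TM^{-1}x\equiv\mathcal Q(\beta)\pmod1,\qquad\Big|x^TM^{-1}x-\sum_{|\gamma_i|\ge1}\frac{(\psi_i\cdot w)^2}{\gamma_i}\Big|\le n^{O(1)}.
\end{equation}

(a) Here $z^TB^{-1}z=c$ is a bounded integer, so $\mathcal Q(\beta)=0$. Polarizing at each prime, we find $\zeta\in\mathcal G$ such that $\mathcal Q(\zeta)$ has order $d_1$ or $d_1/2$. For any $\beta_0$, the equation $\mathcal Q(\beta_0+s\zeta)=0$ is a congruence $a_2s^2+a_1s+a_0\equiv0\pmod{d_1}$ with $\gcd(a_2,d_1)\le2$. Two roots modulo $q^e$ satisfy $(s-s')(a_2(s+s')+a_1)\equiv0$, so there are at most $3q^{e/2}$ of them. Thus $\mathcal Q$ vanishes on at most a fraction $e^{O(n)}d_1^{-1/2}$ of $\mathcal G$, and we save $\frac12\ln d_1$ in (i).

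By \eqref{eq:quad}, the integer parts of $\psi_i\cdot w$ for $i\ge2$ determine $(\psi_1\cdot w)^2$ to within $n^{O(1)}g_1$. This saves a further $\frac12\ln g_1$ in (ii).

(b) Mark the objects belonging to $B^+$ with a plus sign, and transfer $\phi_i^+,\psi_i^+$ to the coordinates of $B^+$ by applying $(U^T)^{-1}$. Then \eqref{eq:basis} holds for $B^+$. The block inversion formula gives, for vectors $\phi,\phi^+$ of the appropriate lengths,
$$(\phi^TB^{-1}z)\,\big((\phi^+)^T(B^+)^{-1}e_t\big)=\phi^T\big(B^{-1}-(B^+)^{-1}\big)\phi^+,$$
where $\phi$ and $B^{-1}$ are padded with zeros on the right side.

Apply this to $\phi_i,\phi_i^+$. Put $m_i=d_i\phi_i\cdot w$, and define $m_i^+$ likewise. By \eqref{eq:basis}, the right side has denominator dividing $\mathrm{lcm}(d_i,d_i^+)$. So $\gcd(d_i,d_i^+)$ divides $m_im_i^+$, and
$$\gcd(m_i,d_i)\gcd(m_i^+,d_i^+)\ge\gcd(d_i,d_i^+).$$
By first specifying the two factors on the left, we save $\ln\gcd(d_i,d_i^+)$ in the two descriptions together.

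Next apply the identity to $\psi_i,\psi_i^+$. With \eqref{eq:basis} it gives
$$\max(1,|\psi_i\cdot w|)\max(1,|\psi_i^+\cdot w^+|)\le n^{O(1)}\max(g_i,g_i^+).$$
By first specifying the orders of magnitude of these factors, we save $\ln\min(g_i,g_i^+)-O(\ell)$. Hence
$$f^-+f^+\ge\sum_{i\le K}\big(\ln\gcd(d_i,d_i^+)+\ln\min(g_i,g_i^+)\big)-o(\Delta),$$
and (b) follows from \eqref{eq:interlace} with $r=1$.

For (c) and (d), unmarked objects belong to $B^+$. We first note that
\begin{equation}\label{eq:det}
\CC(\mathcal Q(\beta)\mid G)\le\rho(B)+o(\Delta).
\end{equation}
Indeed $\mathcal Q(\beta)\equiv\det B/\det B^+$, and $G$ determines $|\det B^+|$. If $B$ is singular there is nothing to prove. Otherwise, by \eqref{eq:interlace}, every prime dividing $\det B$ but not $\det B^+$ is counted in $\rho(B)$. We specify the product of these primes, and then the signs and all the exponents in $\det B$.

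(c) If $q$ is counted in $\rho(B^+)$, the $q$-part of $\mathcal G$ is cyclic, and on it $\mathcal Q(s)=us^2/q^e$ with $u$ a unit. So $\mathcal Q(\beta)$ determines $s$ modulo $q$ up to sign. Thus each value of $\mathcal Q$ is taken on at most a fraction $e^{O(n)-\rho(B^+)}$ of $\mathcal G$. Now use \eqref{eq:det}.

(d) Let $\zeta\in\mathcal G$ have order $d_1$, and let $N=|\mathcal G|/d_1\le e^{\theta\Delta+o(\Delta)}$. Then $N\mathcal G$ consists of multiples of $\zeta$. If $d$ is the order of $\mathcal Q(\zeta)$, then $dN\zeta$ pairs trivially with $\mathcal G$, so $d\ge d_1/N$. Write $N\beta=s\zeta$. Multiplication by $N$ has kernel of size at most $N^2$, so $s$ modulo $d$ leaves at most $N^3$ possibilities for $\beta$.

Let $m=\gcd(s,d)$. Given $m$, there are at most $d/m$ residues $s$, so
$$f^+\ge\ln m-3\ln N-o(\Delta).$$
On the other hand, $\mathcal Q(\beta)$ determines $s^2$ modulo $d$. Working modulo each prime power, we see that at most $e^{O(n)}m$ residues have this square and have $\gcd(s,d)=m$. By \eqref{eq:det},
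$$f^+\ge\ln d_1-\rho(B)-\ln m-3\ln N-o(\Delta).$$
Adding the two inequalities proves (d). \qed

\section{Proof of Lemma \ref{lem:entropy}}

We need some entropic sumset estimates. For finitely supported random variables in a torsion-free abelian group, the Ruzsa distance is
$$\dd[X;Y]:=\HH(X'-Y')-\tfrac12\HH(X)-\tfrac12\HH(Y),$$
where $X',Y'$ are independent copies of $X,Y$. It is symmetric, nonnegative and obeys the triangle inequality \cite{Tao}. We use the following facts.

E1 (Kaimanovich--Vershik \cite{KV}). For independent $U_0,\dots,U_m$,
$$\HH(U_0+\dots+U_m)-\HH(U_0)\le\sum_{i\ge1}\big(\HH(U_0+U_i)-\HH(U_0)\big).$$

E2 (Tao's entropic Balog--Szemer\'edi--Gowers theorem \cite[Theorem 3.1]{Tao}). Suppose that $\II(X;Y)\le r$ and $\HH(X+Y)\le\frac12\HH(X)+\frac12\HH(Y)+r$. Then the distance between the laws of $X$ given $Y=y$ and of $-Y$ given $X=x$ is $O(r)$, on average over $(x,y)$ drawn from the law of $(X,Y)$. By the triangle inequality, the law of $X$ given $Y$ is on average at distance $O(r)$ from itself.

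E3 (cf.\ \cite{GMT}). $\dd[X;2^jX]\le(3j+1)\dd[X;X]$.

To see E3, let $X,X',X''$ be independent copies. Then $X-2X'$ is a function of $(X,X')$ and also of $(X-X'-X'',X''-X')$, and these two pairs determine all three variables. Submodularity and E1 give $\dd[X;2X]\le3\dd[X;X]$. Now use the triangle inequality.

\subsection*{The exposure process}
Let $A_N$ be the upper left $N\times N$ minor of $A$, where $n-n/\ell^5\le N\le n$. For $n^{0.9}\le w\le10K$, let $\Gamma_{N,w}$ be its window on the last $w$ indices. For $i$ outside this window, put
$$\Phi(N,w):=\HH(\Gamma_{N,w}),\qquad a(N,w):=\HH(Z(e_i)\mid\Gamma_{N,w}).$$
By symmetry, other index sets of the same sizes give the same values.

When a pair is not admissible we set $Z=0$. This has probability at most $e^{-n^{0.8}}$, so it contributes $o(1)$ to the entropy inequalities below, and we omit these terms. Lemma \ref{lem:window} gives $a(N,w)\le\Delta+o(\Delta)$ and
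\begin{gather}
a(N,w)\le\Phi(N,w+1)-\Phi(N,w)\le a(N,w)+O(K),\label{eq:inc}\\
a(N,w+j)\le a(N,w)+O(j\ell).\label{eq:mono}
\end{gather}

For $N<n$, let $x\in\{0,1\}^N$ be the column added in passing to $A_{N+1}$, and put $b(N,w):=\HH(Z(x)\mid\Gamma_{N,w})$. Restricting to $y_{N+1}=0$, we see that $\Gamma_{N+1,w+1}$ determines both $\Gamma_{N,w}$ and $Z(x)$. With \eqref{eq:inc} this gives
\begin{equation}\label{eq:step}
\Phi(N+1,w+1)-\Phi(N,w+1)\ge b(N,w)-a(N,w)-O(K).
\end{equation}

Let $\delta_N$ be the expected relative entropy of $x$ given $A_N$, with respect to product measure. Call $N$ \textbf{good} if $\delta_N\le\ell^{12}$. By the chain rule $\sum_N\delta_N\le\Delta$, so only $o(K)$ values of $N$ are not good.

Set $u=\lfloor n^{0.01}\rfloor$ and
$$\tau(N,w):=\Delta/u+u^4|a(N,w)-a(N,w+u^4)|.$$
By \eqref{eq:mono} and telescoping, the average of $\tau(N,w)$ over $4K\le w<8K$ is $O(\Delta/u)$. The main point is that a deficiency in $a$ forces growth in \eqref{eq:step}.

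\begin{lemma}\label{lem:growth}
Let $N$ be good and $4K\le w<8K$. Then, omitting the arguments $(N,w)$,
$$b-a+O(\tau)\ge c\,\ell^{-3}\max\{0,\ \Delta-o(\Delta)-a\},$$
where $c>0$ is a constant.
\end{lemma}

Assume this for now. Let $\Psi(N)$ be the average of $\Phi(N,w+1)/w$ over $4K\le w<8K$. By \eqref{eq:inc} and \eqref{eq:mono}, the average of $a(N,w)$ is at most $\Psi(N)+o(\Delta)$. So for good $N$, \eqref{eq:step} and Lemma \ref{lem:growth} give
$$\Psi(N+1)\ge\Psi(N)+\frac{c}{8K\ell^3}\big(\Delta-o(\Delta)-\Psi(N)\big).$$
For the other $N$ we have $\Psi(N+1)\ge\Psi(N)-O(\Delta/K)$, a total loss of $o(\Delta)$. There are about $K\ell^5$ steps, so $\Psi(n)\ge\Delta-o(\Delta)$.

Let $w_0=\lceil n^{0.9}\rceil$. By Minkowski's second theorem, a primitive lattice of rank $w_0$ in $\Z^{2w_0}$ with covolume $e^{O(\Delta)}$ is determined by $w_0$ vectors whose lengths have product $e^{O(\Delta)}$. Hence $\Phi(n,w_0)=O(w_0\Delta)=o(K\Delta)$. By \eqref{eq:inc}, there is $4K\le w<8K$ with
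$$\sum_{j=w_0}^wa(n,j)\ge w\Delta-o(K\Delta).$$
Every term is at most $\Delta+o(\Delta)$, so $a(n,j)\ge\Delta-o(\Delta)$ for some $j\ge2K$. Lemma \ref{lem:entropy} now follows from \eqref{eq:mono}.

\subsection*{Proof of Lemma \ref{lem:growth}}
Write $\Gamma=\Gamma_{N,w}$, $X=Z(x)$ and $Z_i=Z(e_i)$. We show that if $b$ is close to $a$, then $X$ has small doubling, and that small doubling forces the entropy of $X$ to be close to $\Delta$.

\smallskip
\emph{Step 1: a nearly independent increment.} Take $u^4$ indices outside the window, and add them to it one at a time. By Lemma \ref{lem:window}(c) and \eqref{eq:mono}, their signatures have joint entropy at least $u^4a(N,w+u^4)-O(u^8\ell)$ given $\Gamma$. Conditioning on $X$ lowers this by $O(\Delta)$. Split the indices into $u$ sets of size $u^3$. One of these sets, $T$, satisfies
\begin{equation}\label{eq:T}
\HH(Z_T\mid\Gamma,X)\ge|T|a-O(\tau),\qquad Z_T:=(Z_i)_{i\in T}.
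\end{equation}

Obtain $x^*$ by resampling $x_T$, conditionally on $A_N$ and the other entries of $x$. Put $\sigma=x^*-x$ and $Y=Z(\sigma)=\sum_{i\in T}\sigma_iZ_i$. Then $(\Gamma,X+Y)$ has the same law as $(\Gamma,X)$. Since $\HH(\sigma)=O(u^3)$, \eqref{eq:T} gives
\begin{equation}\label{eq:XY}
\HH(X+Y\mid\Gamma)=b,\qquad\II(X;Y\mid\Gamma)=O(\tau).
\end{equation}

We claim that also
\begin{equation}\label{eq:Y}
\HH(Y\mid\Gamma)\ge a-O(\tau).
\end{equation}
Let $\pi$ be the average of two laws: that of $Z_i$ given $\Gamma$, and the uniform law on the list in Lemma \ref{lem:window}(b), with $0$ adjoined. Put $\lambda_i=-\ln\pi(Z_i)$. Then $0\le\lambda_i\le2\Delta$ and $a\le\E\lambda_i\le a+1$. Let $\lambda^*$ be the largest $\lambda_i$ with $\sigma_i\ne0$, or $0$ if $\sigma=0$.

Given $Y$ and $\sigma$, a signature $Z_i$ with $\sigma_i\ne0$ can be recovered from the others. Encoding the others according to $\pi$, we get
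$$\HH(Z_T\mid\Gamma)\le\HH(Y\mid\Gamma)+|T|a-\E\lambda^*+O(u^3).$$
Let $\bar\lambda$ be the mean of the $\lambda_i$ over $T$. The set of $i\in T$ with $\lambda_i\ge\bar\lambda-\Delta/u$ is determined by $A_N$ and has size $\Omega(u^2)$. Given $A_N$, the pair $(x_T,x_T^*)$ has expected relative entropy at most $2\delta_N$. By \eqref{eq:KL}, $\sigma$ vanishes on this set with probability $O(\ell^{12}/u^2)$. Hence $\E\lambda^*\ge a-O(\Delta/u)$, and \eqref{eq:Y} follows from \eqref{eq:T}.

\smallskip
\emph{Step 2: small doubling.} For each value of $\Gamma$, apply E2 with
$$r=2\II(X;Y)+\HH(X+Y)-\tfrac12\HH(X)-\tfrac12\HH(Y).$$
This choice is allowed, because $\HH(X+Y)\ge\max(\HH(X),\HH(Y))-\II(X;Y)$. Let $X_0$ have the law of $X$ given $(\Gamma,Y)$. By \eqref{eq:XY} and \eqref{eq:Y},
\begin{equation}\label{eq:doubling}
0\le D:=\E\,\dd[X_0;X_0]\le C\,(b-a+O(\tau)).
\end{equation}

\emph{Step 3: a wide vector.} Let $J=\lceil\log_2n\rceil$ and $s=\lceil\ell\rceil$. Given $(A_N,Y)$, take independent copies $x_{j,i}$ of $x$, and put
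$$\xi:=\sum_{j=0}^{J-1}2^j\sum_{i=1}^sx_{j,i}\in[0,2sn]^N.$$
Take $X_0$ independent of everything else given $(\Gamma,Y)$. Apply E1 to $X_0-Z(\xi)$, conditionally on $(A_N,Y)$. In each term on the right, weakening the conditioning to $(\Gamma,Y)$ can only increase the entropy, and $Z(x_{j,i})$ then becomes an independent copy of $X_0$. By E3,
\begin{equation}\label{eq:upper}
\HH(Z(\xi)\mid A_N,Y)\le b+s\sum_{j<J}\E\,\dd[X_0;2^jX_0]\le b+O(\ell^3)D .
\end{equation}

For a lower bound, suppose first that the $x_{j,i}$ have independent Bernoulli($p$) entries. Each coordinate of an inner sum is even with probability $1/2+O(n^{-\Omega(1)})$. Revealing binary digits one at a time, we see that every atom of $\xi$ has mass at most $(2/n)^N$.

The fibers of $Z$ are cosets of the lattice generated by the rows of $R$. This lattice has rank $m=N-w$, covolume $e^{\Delta+o(\Delta)}$, and a fundamental domain of diameter at most $n^{3/2}$. Comparing volumes with an $m$-dimensional ball of radius $O(sn^{3/2})$, we find that each fiber has at most $O(sn)^me^{-\Delta+o(\Delta)}$ points in $[0,2sn]^N$. So every atom of $Z(\xi)$ has mass at most $e^{-\Delta+o(\Delta)}$.

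The true law of the $x_{j,i}$ given $(A_N,Y)$ has expected relative entropy at most $sJ(\delta_N+O(u^3))=o(\Delta)$ with respect to this product law. Therefore $\HH(Z(\xi)\mid A_N,Y)\ge\Delta-o(\Delta)$. With \eqref{eq:upper} this gives
$$\Delta-o(\Delta)-a\le b-a+O(\ell^3)D,$$
and the lemma follows from \eqref{eq:doubling}. \qed

\section{Proofs of Theorems \ref{thm:graph} and \ref{thm:sign}}

\textbf{Proof of Theorem \ref{thm:graph}:} By Lemma \ref{lem:regular}, we may assume that all the matrices in question are regular. Suppose that one of them is singular. Changing a diagonal entry at an index in the support of the kernel lowers the corank by exactly one; this reduction is also used in \cite{OAI}. So one of the matrices lies in $\mathcal A$.

There are at most $e^{O(n)}n^{(\kappa-\ep)n}$ choices for the changed pairs and the diagonal. For a fixed choice, the law of the modified matrix has density $e^{O(n)}$ with respect to $\mu$. Since $\kappa\le1/2$, Theorem \ref{thm:main} bounds the total probability by
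$$e^{O(n)}\,n^{(\kappa-\ep)n}\,n^{-(1/2-o(1))n}\le n^{-(\ep-o(1))n}.$$
The upper bound on $\Res(Q)$ was given in the introduction. \qed

\medskip
\textbf{Proof of Theorem \ref{thm:sign}:} Almost surely $(1/2+o(1))n$ switches make the first two rows of $S=S_n$ equal.

Conversely, let $S'$ be obtained by at most $(1/2-\ep)n$ off-diagonal switches and any diagonal ones. Some index $r$ meets none of the off-diagonal switches. Put $s=S'_{rr}$. The Schur complement of $S'$ at $(r,r)$ has entries $-2sS_{ri}S_{rj}B'_{ij}$, where
$$B'_{ij}:=\tfrac12(1-sS_{ri}S_{rj}S'_{ij})\in\{0,1\}\qquad(i,j\ne r).$$
So $S'$ is singular if and only if $B'$ is.

Define $B$ by the same formula with $S_{ij}$ in place of $S'_{ij}$. For fixed $r$ and $s$, its off-diagonal part has the law of $Q(n-1,1/2)$. It differs from $B'$ in at most $(1/2-\ep)n$ positions above the diagonal. Theorem \ref{thm:graph}, applied with $\ep/2$, and a union bound over the $2n$ pairs $(r,s)$ complete the proof. \qed

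\section{Open Problems}

Regularity fails when a row is very close to zero or to another row. Our argument therefore does not give the exact value of the resilience.

\begin{conjecture}
For fixed $p<1/2$, almost surely $\Res(Q(n,p))$ equals the minimum degree of $G(n,p)$.
\end{conjecture}

At $p=1/2$ the second order term seems more delicate. The number of ways to make $n/2$ changes and the bound in Theorem \ref{thm:main} cancel to leading order. Dependencies involving many rows may therefore compete with a pair of equal rows.

Finally, we have used throughout that $p$ is fixed. We expect the same answer for sparse graphs.

\begin{conjecture}
If $p\le1/2$ and $np/\ln n\to\infty$, then almost surely $\Res(Q(n,p))=(1+o(1))np$.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{CJMS} M. Campos, M. Jenssen, M. Michelen and J. Sahasrabudhe, The singularity probability of a random symmetric matrix is exponentially small, \emph{J. Amer. Math. Soc.} 38 (2025).

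\bibitem{CMMM} M. Campos, L. Mattos, R. Morris and N. Morrison, On the singularity of random symmetric matrices, \emph{Duke Math. J.} 170 (2021).

\bibitem{CTV} K. Costello, T. Tao and V. Vu, Random symmetric matrices are almost surely nonsingular, \emph{Duke Math. J.} 135 (2006).

\bibitem{CV} K. Costello and V. Vu, On the rank of random sparse matrices, \emph{Combin. Probab. Comput.} 19 (2010).

\bibitem{FLM} A. Ferber, K. Luh and G. McKinley, Resilience of the rank of random matrices, arXiv:1910.03619.

\bibitem{GMT} B. Green, F. Manners and T. Tao, Sumsets and entropy revisited, \emph{Random Structures Algorithms} 66 (2025).

\bibitem{Hal} G. Hal\'asz, Estimates for the concentration function of combinatorial number theory and probability, \emph{Period. Math. Hungar.} 8 (1977).

\bibitem{KV} V. Kaimanovich and A. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983).

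\bibitem{LV} M. Li and P. Vit\'anyi, \emph{An Introduction to Kolmogorov Complexity and Its Applications}, Springer.

\bibitem{LYY} H. Liang, K. Yu and T. Yu, Exponential singularity and rank bounds for random symmetric matrices, arXiv:2610.39424.

\bibitem{OAI} OpenAI, The sharp exponential rate of singularity for symmetric Bernoulli matrices, preprint, October 2026, github.com/openai/math.

\bibitem{SV} B. Sudakov and V. Vu, Local resilience of graphs, \emph{Random Structures Algorithms} 33 (2008).

\bibitem{Tao} T. Tao, Sumset and inverse sumset theory for Shannon entropy, \emph{Combin. Probab. Comput.} 19 (2010).

\bibitem{Vu1} V. Vu, Random discrete matrices, arXiv:math/0611321.

\bibitem{Vu2} V. Vu, Recent progress in combinatorial random matrix theory, arXiv:2005.02797.

\end{thebibliography}

\end{document}
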